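\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Gradient regularity with general growth]{The sharp range of gradient regularity for fractional nonlocal equations with general growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fractional $G$-Laplacian; general growth; Lipschitz continuity; gradient H\"older continuity; counterexample}
\subjclass[2020]{35R11; 47G20; 35D30; 35B65}

\begin{abstract}
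We determine when weak solutions of the fractional $G$-Laplace equation have H\"older continuous gradients. If $G$ has upper growth index $q$ and $G'$ is $\gamma$-H\"older continuous in a scale invariant sense, $0\le\gamma\le1$, the sharp condition is $q(1-s)<1+\gamma$. No lower bound on $G''$ is needed. In particular, the nonlocal analogue of Lieberman's $C^{1,\alpha}$ theorem holds exactly when $q(1-s)<2$. Under Lieberman's condition, bounded solutions are Lipschitz continuous for all $s$ and $q$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper is concerned with the differentiability of weak solutions to
\begin{equation}\label{pde}
(-\Delta)^s_Gu=0\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is a bounded domain, $0<s<1$, and
\[
(-\Delta)^s_Gu(x):=\mathrm{p.v.}\int_{\R^n}g\left(\frac{u(x)-u(y)}{|x-y|^s}\right)\frac{dy}{|x-y|^{n+s}}.
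\]
Here $g:\R\to\R$ is odd, continuous and strictly increasing, and
\begin{equation}\label{growth}
1<p\le\frac{tg(t)}{G(t)}\le q<\infty\quad\text{for }t>0,\qquad G(t):=\int_0^tg(\tau)\,d\tau.
\end{equation}

The local counterpart of \eqref{pde} is $\operatorname{div}(g(|Du|)Du/|Du|)=0$. Lieberman \cite{Lie} proved that its solutions are of class $C^{1,\alpha}$ if $g\in C^1(0,\infty)$ and
\begin{equation}\label{lieb}
p-1\le\frac{tg'(t)}{g(t)}\le q-1\quad\text{for }t>0,
\end{equation}
a condition which implies \eqref{growth}. Our aim is to decide whether this theorem has a nonlocal analogue.

Byun, Kim and Ok \cite{BKO} showed that weak solutions to \eqref{pde} are locally bounded and H\"older continuous under \eqref{growth} alone, even for measurable kernels. This extended the work of Di Castro, Kuusi and Palatucci \cite{DKP} on $p$-growth. Related H\"older estimates are in \cite{CKW1,FSV,Sch}, and Harnack inequalities in \cite{BKS,CKW2}. More is known for the fractional $p$-Laplacian, $g(t)=|t|^{p-2}t$. Explicit H\"older exponents were found by Brasco, Lindgren and Schikorra \cite{BLS}. Lipschitz continuity for $p(1-s)<2$ is due to Biswas and Topp \cite{BT} and Biswas and Sen \cite{BS}. Giovagnoli, Jesus and Silvestre \cite{GJS} then proved $C^{1,\alpha}$ regularity for $2\le p<2/(1-s)$. See Zhang \cite{Zha} for the singular case and Fang and Zhang \cite{FZ} for double phase equations. To our knowledge, no Lipschitz or $C^{1,\alpha}$ estimate has been available for general $g$.

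The answer depends on the smoothness of $g$, which we measure by the condition
\begin{equation}\label{hol}
g((1+\ep)t)-g(t)\le H\ep^\gamma g(t)\quad\text{for }t>0,\ 0<\ep\le1,
\end{equation}
where $\gamma\in[0,1]$ and $H\ge1$. For $\gamma=0$ this follows from \eqref{growth} and is no restriction. For $\gamma=1$ it follows from the upper bound in \eqref{lieb}. With the function spaces and the tail recalled in Section~\ref{sec2}, our main result reads as follows.

\begin{theorem}\label{main}
Assume \eqref{growth}, \eqref{hol} and
\begin{equation}\label{range}
q(1-s)<1+\gamma.
\end{equation}
Let $u\in\mathbb W^{s,G}(\Omega)\cap L^g_s(\R^n)$ be a weak solution to \eqref{pde}. Then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$, and for every $B_r(x_0)\Subset\Omega$,
\[
r\|Du\|_{L^\infty(B_{r/4}(x_0))}+r^{1+\alpha}[Du]_{C^{0,\alpha}(B_{r/4}(x_0))}\le c\,\mathcal M,
\]
where
\begin{equation}\label{defM}
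\mathcal M:=r^sG^{-1}\left(\frac1{|B_r|}\int_{B_r(x_0)}G\left(\frac{|u|}{r^s}\right)dx\right)+r^sg^{-1}\big(r^s\Tail(u;x_0,r/2)\big).
\end{equation}
The constants $\alpha\in(0,1)$ and $c$ depend only on $n,s,p,q,\gamma$ and $H$.
\end{theorem}

The range \eqref{range} is sharp for every $\gamma$, including at its endpoint.

\begin{theorem}\label{sharp}
Let $1<p<q$, $\gamma\in[0,1]$ and $q(1-s)\ge1+\gamma$.
\begin{enumerate}
\item There are a function $g$ satisfying \eqref{growth} and \eqref{hol}, and a weak solution $u\in L^\infty(\R^n)$ to \eqref{pde} in $B_1$, such that $u$ is not $C^{1,\alpha}$ near the origin for any $\alpha>0$. If $\gamma=1$, then $g$ is of class $C^1$ and satisfies \eqref{lieb}.
\item If $q(1-s)>1+\gamma$, there is also an example satisfying \eqref{growth} and \eqref{hol} in which $u$ is not differentiable at the origin. If $\gamma=1$, this $g$ is locally Lipschitz and satisfies \eqref{lieb} except at one point.
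\end{enumerate}
In both examples $g(t)/t^{p-1}$ is nondecreasing on $(0,\infty)$.
\end{theorem}

Lipschitz continuity survives beyond this threshold.

\begin{theorem}\label{lip}
Assume \eqref{growth}, and that either $q(1-s)<2$ or
\begin{equation}\label{mono}
g(t)/t^{\delta_0}\ \text{ is nondecreasing on $(0,\infty)$ for some }\delta_0>0.
\end{equation}
Then every weak solution $u\in\mathbb W^{s,G}(\Omega)\cap L^\infty(\R^n)$ to \eqref{pde} is locally Lipschitz continuous, and
\[
\|Du\|_{L^\infty(B_{r/2}(x_0))}\le c\,r^{-1}\|u\|_{L^\infty(\R^n)}\quad\text{for }B_r(x_0)\Subset\Omega,
\]
where $c$ depends only on $n,s,p,q$ and, in the second case, $\delta_0$.
\end{theorem}

\begin{remark}
Fix $s$ and $1<p<q$.
\begin{enumerate}
\item In Lieberman's class \eqref{lieb}, bounded solutions are always locally Lipschitz, and $C^{1,\alpha}$ regularity holds throughout the class if and only if $s>1-2/q$.
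\item In the class \eqref{growth} of \cite{BKO}, $C^{1,\alpha}$ regularity holds throughout the class if and only if $s>1-1/q$. This has no local counterpart. Indeed, $\int_1^{|x|}g^{-1}(\rho^{1-n})\,d\rho$ solves the local equation away from the origin, and its gradient is not H\"older continuous if $g-g(1)$ vanishes to infinite order at $1$.
\item Theorem~\ref{sharp} concerns classes of nonlinearities and says nothing about pure powers. We do not know whether \eqref{mono} can be dropped from Theorem~\ref{lip} when $q(1-s)\ge2$.
\end{enumerate}
\end{remark}

The main difficulty is that $g'$ need not exist and has no positive lower bound, so the linearized kernel may be concentrated near a sparse family of hypersurfaces. We replace pointwise information on $g'$ by one observation: since $s<1$, the function $h\mapsto P\cdot h/|h|^s$ is strictly increasing in the direction of $P$. A small error in the argument of $g$ can therefore be traded for a small translation of the variable of integration, and this uses only the monotonicity of $g$. We combine this with the doubling of variables of Ishii and Lions \cite{IL}. That method was applied to the fractional $p$-Laplacian in \cite{BT,BS}, and to solutions minus affine functions in \cite{GJS}. Solutions with nearly constant gradient are treated by linearization, in the spirit of Savin \cite{Sav}, and the general case is reduced to this one by a Liouville theorem. The proof of the latter uses the positive long range term of the energy inequality, as in \cite{CCV,GJS}. The counterexamples exploit a nonlocal effect: the exterior datum can make $(u(y)-u(0))/|y|^s$ equal to a singular point of $g$ on a set of positive measure.

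Section~\ref{sec2} fixes notation and recalls what we need from \cite{BKO}. Section~\ref{sec3} contains the estimates at contact points. Theorems~\ref{main} and~\ref{lip} are proved in Section~\ref{sec4}, and Theorem~\ref{sharp} in Section~\ref{sec5}.

\section{Preliminaries}\label{sec2}

We write $B_r=B_r(0)$ and $A_\rho=B_{2\rho}\setminus B_\rho$. The letter $c\ge1$ denotes a constant that may change from line to line. Unless stated otherwise it is \emph{universal}, meaning that it depends only on the parameters in the theorem being proved. Sums over $\rho$ run over dyadic radii. We fix
\[
\ep_*:=\frac{1-s}8,\qquad dm(h):=\frac{dh}{|h|^{n+s}}.
\]

\subsection{The nonlinearity}
By \eqref{growth},
\begin{equation}\label{g1}
\frac pq\,a^{p-1}g(t)\le g(at)\le\frac qp\,a^{q-1}g(t)\qquad(a\ge1,\ t\ge0).
\end{equation}
The contribution of $A_\rho$ to the operator, for a function of slope $M$, is measured by
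\[
\Phi_M(\rho):=\rho^{-s}g(M\rho^{1-s}).
\]
Comparable values of $M$ give comparable functions $\Phi_M$, and
\begin{equation}\label{Phi}
c^{-1}a^{p(1-s)-1}\le\frac{\Phi_M(a\rho)}{\Phi_M(\rho)}\le c\,a^{q(1-s)-1}\qquad(a\ge1).
\end{equation}
Let $t'<t$ and $S=\max\{|t|,|t'|\}$. Distinguishing whether or not $t-t'\ge S/2$, we find
\begin{align}
g(t)-g(t')&\le c\,g(S)\big((t-t')/S\big)^\gamma&&\text{under \eqref{hol}},\label{g2}\\
g(t)-g(t')&\ge c^{-1}g(S)(t-t')/S&&\text{under \eqref{mono}}.\label{g3}
\end{align}

\subsection{Weak solutions and tails}
The space $\mathbb W^{s,G}(\Omega)$ consists of the measurable functions $u$ on $\R^n$ with
\[
\int_\Omega G(|u|)\,dx+\int_\Omega\int_{\R^n}G\left(\frac{|u(x)-u(y)|}{|x-y|^s}\right)\frac{dy\,dx}{|x-y|^n}<\infty.
\]
We write $u\in L^g_s(\R^n)$ if
\[
\Tail(u;x_0,r):=\int_{|h|>r}g\left(\frac{|u(x_0+h)|}{|h|^s}\right)dm(h)
\]
is finite for all $x_0$ and $r>0$. Given $u$, put
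\[
U_x(h):=u(x+h)-u(x),\qquad w_x(h):=\frac{U_x(h)}{|h|^s},\qquad F_r(x):=\int_{|h|>r}g(w_x(h))\,dm(h).
\]
We also write $w(x,y)=w_x(y-x)$. A function $u\in\mathbb W^{s,G}(\Omega)\cap L^g_s(\R^n)$ is a \emph{weak solution} to \eqref{pde} if
\[
\int_{\R^n}\int_{\R^n}g(w_x(h))\big(\varphi(x+h)-\varphi(x)\big)\,dm(h)\,dx=0
\]
for all $\varphi\in\mathbb W^{s,G}(\Omega)$ vanishing outside $\Omega$. For Lipschitz $\varphi$ with compact support in $\Omega$ and any $r>0$, this gives
\begin{equation}\label{weak}
\frac12\int_{\R^n}\int_{B_r}g(w_x(h))\big(\varphi(x+h)-\varphi(x)\big)\,dm(h)\,dx=\int_{\R^n}F_r\varphi\,dx.
\end{equation}

\begin{theorem}[{\cite[Theorem 1.1 and Section 5]{BKO}}]\label{bko}
Assume \eqref{growth}. Every weak solution belongs to $C^{0,\alpha_0}_{\rm loc}(\Omega)$ and satisfies $\|u\|_{L^\infty(B_{r/2}(x_0))}\le c\mathcal M$ for $B_r(x_0)\Subset\Omega$, where $\mathcal M$ is given by \eqref{defM} and $\alpha_0,c$ depend only on $n,s,p,q$. For each $f\in\mathbb W^{s,G}(\Omega)\cap L^g_s(\R^n)$ there is exactly one weak solution equal to $f$ outside $\Omega$.
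\end{theorem}

\subsection{Scaling}
If $u$ is a solution for $g$, then $(u(x_1+\rho x)-b)/a$ is a solution for $t\mapsto Ag(a\rho^{-s}t)$, whenever $a,A,\rho>0$. Conditions \eqref{growth}, \eqref{hol} and \eqref{mono} are unchanged. By Theorem~\ref{bko} and a covering argument, it is thus enough to prove Theorems~\ref{main} and~\ref{lip} in a ball of universal radius about the origin, assuming
\begin{equation}\label{norm}
B_4\Subset\Omega,\qquad g(1)=1,\qquad |u|\le1\ \text{ in }B_4,\qquad \Tail(u;0,4)\le c.
\end{equation}
For Theorem~\ref{lip} we may assume in addition that $|u|\le1$ in $\R^n$.

\section{Auxiliary Estimates}\label{sec3}

In this section we assume only \eqref{growth}. The first two lemmas express the monotonicity of $P\cdot h/|h|^s$ in the direction of $P$.

\begin{lemma}\label{shift}
Let $M>0$, $h\ne0$ and $|z|\le\ep_*|h|$. If
\[
a\le(1+\ep_*)M|h|,\qquad b\ge-(1+\ep_*)M|h|,\qquad b-a\ge(1-4\ep_*)M|z|,
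\]
then $a/|h|^s\le b/|h+z|^s$.
\end{lemma}

\begin{proof}
Both $\kappa=|h+z|^s/|h|^s$ and $1/\kappa$ are at most $1+\frac{s|z|}{(1-\ep_*)|h|}$, and $s\frac{1+\ep_*}{1-\ep_*}\le1-4\ep_*$. Hence $\kappa a\le b$ if $a>0$, and $a\le b/\kappa$ if $b<0$. The case $a\le0\le b$ is trivial.
\end{proof}

\begin{lemma}\label{cross}
Let $P\ne0$, and let $V$ be Lipschitz in $B_{2\rho}$ with $V(0)=0$ and $|DV-P|\le\ep_*|P|$. If $W$ is measurable and $|W-V|\le\ep|P|\rho$ in $A_\rho$, where $\ep\le8$, then
\[
\int_{A_\rho}\left|g\left(\frac{W(h)}{|h|^s}\right)-g\left(\frac{V(h)}{|h|^s}\right)\right|dm\le c\,\ep\,\Phi_{|P|}(\rho).
\]
\end{lemma}

\begin{proof}
We may assume $P=e_1$ and $\ep\le\ep_*$. By Fubini's theorem the integral is at most $\int_\R m(E_\tau)\,dg(\tau)$, where
\[
E_\tau=\{h\in A_\rho:\ |V(h)-\tau|h|^s|\le\ep\rho\}.
\]
On $E_\tau$ we have $|\tau||h|^{s-1}\le1+2\ep_*$, so $E_\tau$ is empty unless $|\tau|\le c\rho^{1-s}$. If $h$ and $h+te_1$ belong to $E_\tau$ with $t>0$, then
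\[
(1-\ep_*)t\le V(h+te_1)-V(h)\le2\ep\rho+s(1+2\ep_*)t.
\]
Thus $t\le c\ep\rho$. It follows that $m(E_\tau)\le c\ep\rho^{-s}$, which proves the lemma.
\end{proof}

\begin{lemma}\label{touch}
Let $u$ be a weak solution and $B_r(x)\Subset\Omega$. If $U_x(h)\le P\cdot h+A|h|^2$ in $B_r$, where $0<Ar\le|P|$, then
\[
F_r(x)\ge-c\,\frac{Ar}{|P|}\,\Phi_{|P|}(r).
\]
\end{lemma}

\begin{proof}
Put $B=B_r(x)$ and $Q(z)=u(x)+P\cdot(z-x)+2A|z-x|^2$. For small $\delta>0$, the function $\varphi=(u-Q+\delta)_+\mathbf 1_B$ is a nonzero test function whose support shrinks to $x$ as $\delta\to0$. Since $g$ is increasing, replacing $u$ by $Q$ on $B\times B$ does not increase the integrand in the weak formulation. Hence
\[
\int\varphi(z)\left[\mathrm{p.v.}\int_Bg\left(\frac{Q(z')-Q(z)}{|z'-z|^s}\right)\frac{dz'}{|z'-z|^{n+s}}+\int_{\R^n\setminus B}\frac{g(w(z,z'))}{|z'-z|^{n+s}}\,dz'\right]dz\ge0.
\]
The function $g(DQ(z)\cdot h/|h|^s)$ is odd in $h$. So Lemma~\ref{cross} and \eqref{Phi} show that the principal value converges uniformly for $z$ near $x$, and that it is at most
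\[
c\sum_{\rho\le r/2}\frac{A\rho}{|P|}\Phi_{|P|}(\rho)+o(1)\le c\,\frac{Ar}{|P|}\Phi_{|P|}(r)+o(1)\quad\text{as }z\to x.
\]
The second integral tends to $F_r(x)$ by dominated convergence.
\end{proof}

For the next estimate fix $\eta\in(0,1)$ and set
\[
\theta:=\frac1{8(q+2)},\qquad\beta:=\frac{\theta\eta(1-s)}{2(n+q)},\qquad\omega(t):=t-\tfrac14t^{1+\beta}\quad(0\le t\le2).
\]
Then $\omega$ is concave, $0<\omega'\le1$ and $t/2\le\omega(t)\le t$.

\begin{proposition}[Two-point estimate]\label{two}
There is $d_0=d_0(n,s,p,q,\eta)>0$ with the following property. Let $\lambda>0$ and $\ell\in\R^n$ satisfy either $\ell=0$ or $\lambda\le\ep_*|\ell|$, and put
\[
M=|\ell|+\lambda,\qquad\phi(z)=\ell\cdot z+\lambda\omega(|z|).
\]
Let $u$ be a weak solution, $y=x+\xi$, $0<d=|\xi|\le d_0$, $\varrho=d^{1-\theta}$ and $B_{3\varrho}(x)\Subset\Omega$. Suppose that, for some $b\in\R^n$ with $|b|\le1/4$,
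\begin{align}
U_y(h)&\le\phi(\xi+h)-\phi(\xi)&&\text{for }|h|\le2\varrho,\label{t1}\\
U_x(h)&\ge\phi(\xi)-\phi(\xi-h)-\lambda\big(b\cdot h+|h|^2/d\big)&&\text{for }|h|\le d/2,\label{t2}\\
U_x(h')-U_y(h)&\ge\phi(\xi)-\phi(\xi+h-h')-\lambda d^{4/3}&&\text{for }|h|,|h'|\le2\varrho.\label{t3}
\end{align}
Then
\[
F_\varrho(y)-F_\varrho(x)\ge\frac\lambda M\,d^{\theta\eta/2}\,\Phi_M(d).
\]
\end{proposition}

\begin{proof}
Throughout, $d$ is small. Let $\nu=\xi/d$, $\rho_1=d^{1+\theta}$ and $P=D\phi(\xi)=\ell+\lambda\omega'(d)\nu$. Then $(1-2\ep_*)M\le|P|\le M$, the function $\phi$ is $M$-Lipschitz, and $|D^2\phi|\le c\lambda/d$ in $B_{d/2}(\xi)$.

\smallskip
\textit{Step 1. The scales below $\rho_1$.} By \eqref{t1} and \eqref{t2}, Lemma~\ref{touch} applies to $u$ at $y$ and to $-u$ at $x$, with $r=\rho_1$ and $A=c\lambda/d$. Using \eqref{Phi}, we get
\begin{equation}\label{t4}
F_{\rho_1}(y)-F_{\rho_1}(x)\ge-c\,\frac\lambda M\,d^{\theta p(1-s)}\Phi_M(d).
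\end{equation}

\smallskip
\textit{Step 2. A translation.} Let $\mathcal A=B_\varrho\setminus B_{\rho_1}$ and $z=\frac\lambda Md^{5/4}\frac P{|P|}$. For $h\in\mathcal A$, \eqref{t3} gives
\[
U_x(h+z)-U_y(h)\ge|P||z|-c\lambda|z|^2/d-\lambda d^{4/3}\ge(1-4\ep_*)M|z|.
\]
Moreover $U_y(h)\le M|h|$ by \eqref{t1}, and $U_x(h')\ge-M|h'|-\lambda d^{4/3}$ by \eqref{t3}. Lemma~\ref{shift} yields $w_y(h)\le w_x(h+z)$. Put $\tilde w(h)=\min\{w_x(h),2M|h|^{1-s}\}$. Then
\[
Z(h):=g(\tilde w(h+z))-g(w_y(h))\ge0\quad\text{in }\mathcal A,
\]
and $|\tilde w(h)|\le2M|h|^{1-s}$ for $\rho_1/2\le|h|\le2\varrho$. Translating the variable of integration, we obtain
\begin{equation}\label{t5}
\begin{split}
\int_{\mathcal A}\big(g(w_x)-g(w_y)\big)\,dm&\ge\int_{\mathcal A}Z\,dm-c|z|\sum_{\rho_1\le\rho\le\varrho}\frac{\Phi_M(\rho)}\rho\\
&\ge\int_{\mathcal A}Z\,dm-c\,\frac\lambda M\,d^{1/8}\Phi_M(d),
\end{split}
\end{equation}
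because the sum is at most $cd^{-1-(q+2)\theta}\Phi_M(d)$.

\smallskip
\textit{Step 3. The gain from concavity.} By \eqref{g1} we can fix $\sigma\in(0,1/4)$ such that $g(2\sigma^{1-s}t)\le\frac12g(2^{s-1}t)$ for all $t>0$. Consider $h=\rho e$ with $|e|=1$, $|e-\nu|\le d^\beta$ and $\sigma d\le\rho\le d/2$. Since $|\xi\pm h|\le d\pm\nu\cdot h+d^{1+2\beta}$, the concavity of $\omega$ gives
\[
\phi(\xi\pm h)-\phi(\xi)\le\pm P\cdot h-c^{-1}\lambda d^{1+\beta}.
\]
As $M|z|=\lambda d^{5/4}$ is much smaller than $\lambda d^{1+\beta}$, we deduce from \eqref{t1} and \eqref{t3} that
\[
w_y(h)\le\frac{P\cdot h}{|h|^s}-c^{-1}\lambda d^{1-s+\beta},\qquad\tilde w(h+z)\ge\frac{P\cdot h}{|h|^s}+c^{-1}\lambda d^{1-s+\beta}.
\]
With $a=|P\cdot e|$ and $\ep=c^{-1}\frac\lambda Md^\beta$, it follows that $Z(\rho e)\ge g((1+\ep)a\rho^{1-s})-g(a\rho^{1-s})$. The integral of this difference with respect to $d\rho/\rho$ telescopes, so that
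\[
\int_{\sigma d}^{d/2}Z(\rho e)\frac{d\rho}\rho\ge\frac{\log(1+\ep)}{1-s}\Big[g\big(a(d/2)^{1-s}\big)-g\big(2a(\sigma d)^{1-s}\big)\Big]\ge c^{-1}\ep\,g(ad^{1-s}).
\]
The directions $e$ as above with $a\ge c^{-1}Md^\beta$ have measure at least $c^{-1}d^{(n-1)\beta}$. Hence
\[
\int_{\mathcal A}Z\,dm\ge c^{-1}\frac\lambda M\,d^{(n+q)\beta}\Phi_M(d)=c^{-1}\frac\lambda M\,d^{\theta\eta(1-s)/2}\Phi_M(d).
\]
Adding \eqref{t4} and \eqref{t5} completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{lip}}\label{sec4}

\subsection{Lipschitz continuity}
The following proposition contains Theorem~\ref{lip}.

\begin{proposition}\label{proplip}
Let $u$ be a weak solution satisfying \eqref{norm}. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] \eqref{hol} and \eqref{range};
\item[(b)] $|u|\le1$ in $\R^n$ and $q(1-s)<2$;
\item[(c)] $|u|\le1$ in $\R^n$ and \eqref{mono}.
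\end{itemize}
Then $u$ is Lipschitz in $B_{1/2}$ with a universal constant.
\end{proposition}

\begin{proof}
In case (a) put
\begin{equation}\label{eta}
\eta:=\min\{s,\ 1+\gamma-q(1-s)\}.
\end{equation}
In case (b) we use the same formula with $\gamma:=1$, without assuming \eqref{hol}. In both cases \eqref{Phi} gives
\begin{equation}\label{dg}
d^\gamma\le c\,d^\eta\Phi_1(d)\qquad(0<d\le1).
\end{equation}
In case (c) put $\eta=s$.

\smallskip
\textit{Step 1. The contact points.} Let $\zeta(x)=(1-|x|^2)^{-4/\eta}$ and
\[
\Theta(L):=\sup\big\{u(y)-u(x)-L\zeta(x)\omega(|y-x|):\ x\in B_1,\ |y-x|\le2\big\}.
\]
It suffices to show that $\Theta(L_0)=0$ for a large universal $L_0$. Suppose that $\Theta(L_0)>0$. Only pairs with $|y-x|\le4/L$ matter in the supremum, so $\Theta(L)=O(L^{-\alpha_0})$ by Theorem~\ref{bko}. Hence there is $L=2^jL_0$, $j\ge0$, with
\[
\Theta:=\Theta(L)>0,\qquad\Theta(2L)\le2^{-\alpha_0/2}\Theta.
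\]
The supremum $\Theta$ is attained at some pair $(x,y)$. Write $\xi=y-x$, $d=|\xi|$, $\nu=\xi/d$, $\varrho=d^{1-\theta}$ and $\lambda=L\zeta(x)$. Since $\Theta(2L)\ge\Theta-\lambda\omega(d)$, we have
\[
\lambda\ge L_0,\qquad0<\lambda d\le4,\qquad\Theta\le c\lambda d.
\]
In particular, $d$ is as small as we wish.

Let $r_0=c_0\lambda^{-\eta/4}$, so that $r_0\ge c^{-1}d^{\eta/4}$ and $\lambda r_0$ is large. Since $1-|x|^2\ge\lambda^{-\eta/4}$, we can choose the universal constant $c_0>0$ so that $B_{3r_0}(x)\subset B_1$ and
\begin{equation}\label{zeta}
|D\zeta|\le\frac{\ep_*}{8r_0}\zeta(x),\qquad|D^2\zeta|\le\frac{\zeta(x)}{r_0^2}\qquad\text{in }B_{3r_0}(x).
\end{equation}
For $|h|,|h'|\le2r_0$, maximality gives
\begin{equation}\label{max}
U_x(h')-U_y(h)\ge\lambda\omega(d)-\lambda\frac{\zeta(x+h')}{\zeta(x)}\,\omega(|\xi+h-h'|).
\end{equation}
Thus \eqref{t1}--\eqref{t3} hold with $\ell=0$ and $b=\omega(d)D\zeta(x)/\zeta(x)$, and Proposition~\ref{two} yields
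\begin{equation}\label{l1}
F_\varrho(y)-F_\varrho(x)\ge d^{\theta\eta/2}\Phi_\lambda(d).
\end{equation}
The definition of $\Theta$ also gives
\begin{equation}\label{l2}
|u(z)-u(z')|\le(1+\ep_*/2)\lambda|z-z'|+c\lambda d\qquad\text{for }z,z'\in B_{3r_0}(x).
\end{equation}

\smallskip
\textit{Step 2. A change of variables.} Put
\[
\tau(h)=\min\{1,|h|/r_0\},\qquad Th=h+\tau(h)\xi,\qquad\Delta(h)=U_x(Th)-U_y(h).
\]
Then
\begin{equation}\label{l3}
\Delta\ge(1-\ep_*)\lambda\tau d.
\end{equation}
For $|h|\le r_0$ this follows from \eqref{zeta} and \eqref{max}, while for $|h|\ge r_0$ we have $\Delta=u(y)-u(x)$.

Let $\mathcal O=\{\varrho/2<|h|<2\}$ in case (a), and $\mathcal O=\{|h|>\varrho/2\}$ otherwise. In $\mathcal O$ the quantities $|U_x(h)|$, $|U_x(Th)|$ and $|U_y(h)|$ are at most $(1+\ep_*)\lambda|h|$. To see this, use \eqref{l2} if $|h|\le2r_0$, and $|u|\le1$ if $|h|>2r_0$. Lemma~\ref{shift}, applied to $U_y(h)$ and $U_x(Th)-\ep_*\Delta(h)$, now shows that
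\begin{equation}\label{l4}
w_x(Th)-w_y(h)\ge c^{-1}\Delta(h)|h|^{-s}>0\quad\text{in }\mathcal O.
\end{equation}
The map $T$ is a bi-Lipschitz bijection of $\R^n$, and $J(h)=\det DT(h)\,(|h|/|Th|)^{n+s}$ satisfies $|J-1|\le c\tau d/|h|\le cd/r_0$. Set
\[
Z(h):=J(h)g(w_x(Th))-g(w_y(h)).
\]
The symmetric difference of $B_\varrho$ and $T(B_\varrho)$ contributes at most $c(d/r_0)\Phi_\lambda(\varrho)\le cd^{1/2}\Phi_\lambda(d)$ to $\int|g(w_x)|\,dm$. So \eqref{l1} implies
\begin{equation}\label{l5}
\int_{|h|>\varrho}Z\,dm\le-\tfrac12d^{\theta\eta/2}\Phi_\lambda(d).
\end{equation}

\smallskip
\textit{Step 3. Cases (a) and (b).} By \eqref{l4}, $Z\ge-c(\tau d/|h|)|g(w_x(Th))|$ in $\mathcal O$. In case (a) and for $|h|\ge2$, we instead use $U_y(h)\le U_x(h+\xi)$ and \eqref{hol} to get $Z\ge-cd^\gamma|g(w_x(Th))|$. Since $\Phi_\lambda(\rho)\le c(\rho/d)^{1-\eta}\Phi_\lambda(d)$ for $\rho\ge d$, we obtain from \eqref{norm} and \eqref{dg} that
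\[
\int_{|h|>\varrho}Z_-\,dm\le\frac{cd}{r_0}\sum_{d\le\rho\le2}\Phi_\lambda(\rho)+cd^\gamma\le c\,d^{3\eta/4}\Phi_\lambda(d).
\]
This contradicts \eqref{l5}.

\smallskip
\textit{Step 4. Case (c).} We only consider $|h|>\varrho$. Let $S(h)=\max\{|w_x(Th)|,|w_y(h)|\}$. By \eqref{g3} and \eqref{l4},
\begin{equation}\label{l6}
Z\ge g(S)\left(\frac{\Delta}{cS|h|^s}-\frac{c\tau d}{|h|}\right).
\end{equation}
Let $\rho=2^i\varrho$, $i\ge0$, and suppose that $Z(h_0)<0$ for some $h_0\in A_\rho$. By \eqref{l3} and \eqref{l6}, $S(h_0)|h_0|^s\ge c^{-1}\lambda\rho$. As $|u|\le1$, this forces $\rho\le c/\lambda$. Therefore
\begin{equation}\label{l7}
\rho^{1-\beta}/r_0\le c\lambda^{-1/4},
\end{equation}
which is small. By \eqref{l2}, there is a cube $Q\subset B_{4\rho}\setminus B_\rho$ near $h_0$, with side $l=\rho/c$ and one edge parallel to $\nu$, on which $S$ is comparable to $\lambda\rho^{1-s}$.

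Consider a segment $\{\bar h+t\nu:0\le t\le l\}\subset Q$ and put $f(t)=U_x(\bar h+t\nu)$. On it,
\[
\Delta=\lambda\omega(d)+\Theta-f(t+d)+f(t+\tau d),\qquad\tau=\tau(\bar h+t\nu).
\]
By the definition of $\Theta$ and \eqref{zeta},
\[
\int_0^l\big(f(t+d)-f(t)\big)\,dt=\int_0^d\big(f(t+l)-f(t)\big)\,dt\le d\Big(\lambda\omega(l)+\frac{c\lambda\rho^2}{r_0}+\Theta\Big).
\]
Since $|f|\le c\lambda\rho$, a change of variables gives $|\int_0^l(f(t+\tau d)-f(t))\,dt|\le c\lambda d\rho^2/r_0$. Using \eqref{l7} and $d/l\le cd^\theta$, we conclude that
\[
\int_0^l\Delta\,dt\ge\tfrac14\lambda dl\,(l^\beta-d^\beta)-\frac{c\lambda d\rho^2}{r_0}\ge c^{-1}\lambda d\rho^{1+\beta}.
\]
Now \eqref{l6} yields
\[
\int_QZ\,dm\ge d\,\Phi_\lambda(\rho)\Big(c^{-1}\rho^{\beta-1}-\frac c{r_0}\Big),\qquad\int_{A_\rho}Z_-\,dm\le\frac{cd}{r_0}\Phi_\lambda(\rho).
\]
By \eqref{l7} again, $\int_{A_\rho}Z_-\,dm\le\frac12\int_{A_\rho\cup A_{2\rho}}Z_+\,dm$. Summing over $\rho$ gives $\int_{|h|>\varrho}Z\,dm\ge0$, contrary to \eqref{l5}.
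\end{proof}

\subsection{Control of the long range terms}
For the rest of this section we assume \eqref{hol} and \eqref{range}, and $\eta$ is given by \eqref{eta}. We first record that, for $0<d\le2\rho$,
\begin{equation}\label{key}
\begin{gathered}
|t|,|t'|\le M\rho^{1-s},\quad|t-t'|\le cMd\rho^{-s}\\
\Longrightarrow\quad\rho^{-s}|g(t)-g(t')|\le c\,\Phi_M(d)(d/\rho)^\eta.
\end{gathered}
\end{equation}
Indeed, write $\max\{|t|,|t'|\}=M\sigma^{1-s}$ with $\sigma\le\rho$. If $\sigma\le d$, the left side is at most $2\Phi_M(d)(d/\rho)^s$. Otherwise \eqref{g2} and \eqref{Phi} bound it by
\[
c\,\Phi_M(\sigma)(\sigma/\rho)^s(d/\sigma)^\gamma\le c\,\Phi_M(d)(d/\sigma)^{1+\gamma-q(1-s)}(\sigma/\rho)^s.
\]

\begin{lemma}\label{far}
Let $|Du-\ell|\le\lambda$ in $B_{2r}(x_0)$ and $M=|\ell|+\lambda$. If $x,y\in B_r(x_0)$ and $0<d=|x-y|\le2\rho\le2r$, then
\[
|(F_\rho-F_r)(x)-(F_\rho-F_r)(y)|\le c_1\frac\lambda M\Phi_M(d)\Big(\frac d\rho\Big)^\eta
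\]
with a universal constant $c_1$.
\end{lemma}

\begin{proof}
We have $|U_x-U_y|\le2\lambda d$ in $B_r$. If $\lambda\ge\ep_*|\ell|$, integrate \eqref{key}. If $\lambda<\ep_*|\ell|$, Lemma~\ref{cross} with $V=U_x$ bounds the contribution of each annulus $A_\sigma$, $\rho/2\le\sigma\le r/2$, by
$c\frac{\lambda d}{M\sigma}\Phi_M(\sigma)\le c\frac\lambda M\Phi_M(d)(d/\sigma)^\eta$. Sum over $\sigma=2^{-j}r$.
\end{proof}

\begin{definition}
Let $\ell\in\R^n$, $\lambda>0$ and $M=|\ell|+\lambda$. A weak solution $u$ is \emph{$(\ell,\lambda)$-controlled in $B_r(x_0)$} if it is Lipschitz with $|Du-\ell|\le\lambda$ in $B_{2r}(x_0)\Subset\Omega$, and
\[
|F_r(x)-F_r(y)|\le2c_1\frac\lambda M\Phi_M(|x-y|)\Big(\frac{|x-y|}r\Big)^\eta\quad\text{for distinct }x,y\in B_r(x_0).
\]
\end{definition}

This notion is compatible with scaling. An $(\ell,\lambda)$-controlled solution is also $(0,M)$-controlled.

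\begin{lemma}\label{start}
A weak solution satisfying \eqref{norm} is $(0,\lambda)$-controlled in $B_{1/4}$ for a universal $\lambda$.
\end{lemma}

\begin{proof}
Let $x,y\in B_{1/4}$ and $d=|x-y|$. If $|z-x|,|z-y|>1/4$, Proposition~\ref{proplip} gives
\[
|w(x,z)-w(y,z)|\le cd(1+S),\qquad S=\max\{|w(x,z)|,|w(y,z)|\}.
\]
Thus $|g(w(x,z))-g(w(y,z))|$ is at most $cd^\eta\Phi_1(d)$ if $S\le1$, by \eqref{key}, and at most $cd^\gamma g(S)$ if $S>1$, by \eqref{g2}. The differences between the kernels and between the domains of integration contribute at most $cd$. By \eqref{norm} and \eqref{dg}, $|F_{1/4}(x)-F_{1/4}(y)|\le cd^\eta\Phi_1(d)$. Since $\Phi_\lambda\ge c^{-1}\lambda^{p-1}\Phi_1$, it remains to take $\lambda$ large.
\end{proof}

\begin{lemma}\label{restrict}
For each $\kappa\in(0,1]$ there are $\vartheta(\kappa),\ep(\kappa)\in(0,1)$, otherwise universal, such that the following holds whenever $u$ is $(\ell,\lambda)$-controlled in $B_r(x_0)$ and $|\ell'-\ell|\le\lambda$.
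\begin{enumerate}
\item If $B_\rho(x_1)\subset B_r(x_0)$ and $|Du-\ell'|\le\kappa\lambda$ in $B_{2\rho}(x_1)$, then $u$ is $(\ell',\kappa\lambda)$-controlled in $B_\sigma(x_1)$ for all $\sigma\le\vartheta(\kappa)\rho$.
\item If $\osc_{B_r(x_0)}(u-\ell'\cdot x)\le\ep(\kappa)\lambda r$, then $|Du-\ell'|\le\kappa\lambda$ in $B_{r/2}(x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof constants may depend on $\kappa$.

(1) The number $M'=|\ell'|+\kappa\lambda$ is comparable to $M$. Write $F_\sigma=(F_\sigma-F_\rho)+(F_\rho-F_r)+F_r$ and apply Lemma~\ref{far} twice. For $x,y\in B_\sigma(x_1)$ and $d=|x-y|$ this gives
\[
|F_\sigma(x)-F_\sigma(y)|\le\big(c_1+c(\sigma/\rho)^\eta\big)\frac{\kappa\lambda}{M'}\Phi_{M'}(d)\Big(\frac d\sigma\Big)^\eta.
\]

(2) We may assume $B_r(x_0)=B_1$. Put
\[
(\tilde\ell,\tilde\lambda)=\begin{cases}(\ell',\ \ep_*\kappa\lambda/8)&\text{if }|\ell'|\ge\kappa\lambda/8,\\(0,\ \kappa\lambda/2)&\text{otherwise},\end{cases}
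\qquad\phi(z)=\tilde\ell\cdot z+\tilde\lambda\omega(|z|).
\]
Then $|\tilde\ell|+\tilde\lambda$ is comparable to $M$, and $\phi(z)\ge\ell'\cdot z+\tilde\lambda|z|/4$. It suffices to show that, for each $x_1\in B_{1/2}$,
\[
u(y)-u(x)-\phi(y-x)-\lambda|x-x_1|^2\le0\quad\text{on }\overline{B_1}\times\overline{B_1},
\]
since we can then take $x=x_1$ and let $y\to x_1$. At a positive maximum, $d=|y-x|$ satisfies $0<d\le c\,\ep(\kappa)$, and $|x-x_1|^2\le2d$ because $|Du-\ell'|\le2\lambda$. The penalization changes by $\lambda(2(x-x_1)\cdot h+|h|^2)$ when $x$ is replaced by $x+h$. For $|h|\le2d^{1-\theta}$ this is at most $c\tilde\lambda d^{3/2-\theta}$. Hence \eqref{t1}--\eqref{t3} hold for $(\tilde\ell,\tilde\lambda)$ if $\ep(\kappa)$ is small. With $\varrho=d^{1-\theta}$, Proposition~\ref{two} and Lemma~\ref{far} give
\[
c^{-1}d^{\theta\eta/2}\frac\lambda M\Phi_M(d)\le F_\varrho(y)-F_\varrho(x)\le3c_1d^{\theta\eta}\frac\lambda M\Phi_M(d),
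\]
which is impossible for small $d$.
\end{proof}

Our goal is the following statement, for some universal $\sigma\in(0,1)$.
\begin{itemize}
\item[(I)] If $u$ is $(\ell,\lambda)$-controlled in $B_r(x_0)$, then it is $(\ell',\lambda/2)$-controlled in $B_{\sigma r}(x_0)$ for some $\ell'$ with $|\ell'-\ell|\le\lambda$.
\end{itemize}
By Lemma~\ref{restrict}(1), (I) can be iterated about every point of $B_{r/2}(x_0)$. It therefore implies
\begin{equation}\label{c1a}
[Du]_{C^{0,\alpha}(B_{r/2}(x_0))}\le c\lambda r^{-\alpha}
\end{equation}
for a universal $\alpha\in(0,1)$.

We prove (I) by compactness. A \emph{blow-up sequence} consists of solutions $u_k$, for nonlinearities $g_k$ satisfying \eqref{growth}, \eqref{hol} and $g_k(1)=1$, such that $u_k(0)=0$, $u_k$ is $(\ell_k,\lambda_k)$-controlled in $B_{R_k}$ with $|\ell_k|+\lambda_k=1$ and $R_k\to\infty$, and
\[
v_k:=(u_k-\ell_k\cdot x)/\lambda_k\to v\quad\text{locally uniformly in }\R^n.
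\]
The $v_k$ are $1$-Lipschitz in $B_{R_k}$, so the last condition always holds for a subsequence. By Helly's theorem we may also assume $g_k\to g_\infty$ pointwise. The limit $g_\infty$ is odd and nondecreasing and satisfies \eqref{g1}, but it may be discontinuous.

Let $\sigma_0=\vartheta(1/2)/4$. If $v$ is affine, Lemma~\ref{restrict} shows that $u_k$ is $(\ell_k+\lambda_kDv,\lambda_k/2)$-controlled in $B_{\sigma_0}$ for large $k$. On the other hand, counterexamples to (I) with $\sigma=1/k$ can be rescaled so that $\sigma r=\sigma_0$, and this does not change the ratio $|\ell|/\lambda$. Consequently,
\begin{equation}\label{principle}
\text{counterexamples to (I) with $\sigma\to0$ yield a blow-up sequence with $v$ not affine.}
\end{equation}

\subsection{Solutions with nearly constant gradient}

\begin{lemma}\label{linear}
If a blow-up sequence has $\lambda_k\to0$, then $v$ is affine.
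\end{lemma}

\begin{proof}
After rotating and dividing by $|\ell_k|$, we may assume $u_k=x_1+\lambda_kv_k$.

\smallskip
\textit{Step 1. The limit kernel.} The function $t(h)=h_1/|h|^s$ satisfies $\partial_1t\ge(1-s)|h|^{-s}$. Hence $(t,h')=(t,h_2,\dots,h_n)$ are smooth coordinates on $\R^n\setminus\{0\}$, in which $dm=j\,dt\,dh'$ with $j$ smooth and positive. Define a Radon measure on $\R^n\setminus\{0\}$ by
\[
d\mu=|h|^{-s}j\,dg_\infty(t)\,dh'.
\]
If $V_k\to V$ locally uniformly, $V$ is continuous and $\zeta\in C_c(\R^n\setminus\{0\})$, then
\begin{equation}\label{conv}
\int\zeta\,\frac{g_k(t+\lambda_kV_k|h|^{-s})-g_k(t)}{\lambda_k}\,dm\to\int\zeta V\,d\mu.
\end{equation}
Indeed, for a constant $a$, the measures $\lambda_k^{-1}(g_k(t+a\lambda_k)-g_k(t))\,dt$ have a fixed sign and converge to $a\,dg_\infty$ as distributions, hence vaguely. For \eqref{conv}, use a fine partition of unity, bound $V_k|h|^{-s}$ above and below by constants on each piece, and use the monotonicity of $g_k$.

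By \eqref{conv} with $V_k=1$ and Lemma~\ref{cross}, $\mu(A_\rho)\le c\max\{\rho^{p(1-s)-2},\rho^{q(1-s)-2}\}$. As $q(1-s)<2$, we get $\int\min\{1,|h|^2\}\,d\mu<\infty$. Moreover, $\supp\mu$ contains $\{h\ne0:h_1=\tau|h|^s\}$ for some $\tau>0$. This set is connected and lies in no hyperplane. A proper closed subgroup of $\R^n$ lies in a discrete union of parallel hyperplanes, so $\supp\mu$ generates a dense subgroup of $\R^n$.

\smallskip
\textit{Step 2. The limit equation.} Write $\delta_hf=f(\cdot+h)-f$. Let $\varphi\in C_c^\infty(\R^n)$ have zero mean, and let $R$ be large with $\mu(\partial B_R)=0$. Use \eqref{weak} for $u_k$ with $r=R$. By Lemma~\ref{far} and the definition of control, the right side is $O(\lambda_kR^{-\eta})$. On the left we may subtract $g_k(t(h))$, which does not depend on $x$. Now divide by $\lambda_k$. By Lemma~\ref{cross}, the region $|h|<\rho$ contributes $O(\rho^{p(1-s)})$ as $\rho\to0$, uniformly in $k$. So \eqref{conv} and dominated convergence in $x$ give
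\[
\int_{\R^n}\int_{B_R}\delta_hv\,\delta_h\varphi\,d\mu\,dx=O(R^{-\eta}).
\]
Take $\varphi=\delta_{-\xi}\varphi_0$ with $\xi\in\R^n$ and $\varphi_0\in C^\infty_c(\R^n)$, move $\delta_{-\xi}$ onto $v$, and let $R\to\infty$. This is allowed because $\delta_\xi v$ is bounded. It follows that every mollification $V$ of $\delta_\xi v$ satisfies
\begin{equation}\label{lin}
\int\big(V(x+h)+V(x-h)-2V(x)\big)\,d\mu(h)=0\quad\text{in }\R^n.
\end{equation}

\smallskip
\textit{Step 3. Conclusion.} We use the argument of Choquet and Deny \cite{CD}. Note that $V$ and all its derivatives are bounded. Let $h_0\in\supp\mu$ and $S=\sup\delta_{h_0}V$. Suitable translates of $V$ converge to a bounded solution $V_\infty$ of \eqref{lin} with $\delta_{h_0}V_\infty\le S=\delta_{h_0}V_\infty(0)$. Evaluating the equation for $\delta_{h_0}V_\infty$ at its maximum points gives $\delta_{h_0}V_\infty(ih_0)=S$ for all $i\in\mathbb N$. Since $V_\infty$ is bounded, $S\le0$. The same applies to $-V$, so $h_0$ is a period of $V$. By Step 1, $V$ is constant. Thus $\delta_\xi v$ is constant for every $\xi$, and $v$ is affine.
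\end{proof}

By \eqref{principle} and Lemma~\ref{linear}, there are universal $\ep_0\in(0,\ep_*]$ and $\sigma$ such that (I) holds whenever $\lambda\le\ep_0|\ell|$. The pair $(\ell',\lambda/2)$ again satisfies this inequality. Therefore
\begin{equation}\label{flat}
\text{\eqref{c1a} holds, with some universal exponent $\alpha_1$, whenever }\lambda\le\ep_0|\ell|.
\end{equation}

\subsection{A Liouville theorem}
Let $\mathcal U$ be the set of limits of blow-up sequences with $(\ell_k,\lambda_k)=(0,1)$. It is closed under locally uniform convergence. By Lemma~\ref{restrict}(1), it is also invariant under $u\mapsto(u(x_0+r\,\cdot)-u(x_0))/r$.

\begin{proposition}\label{liou}
Every $u\in\mathcal U$ is affine.
\end{proposition}

\begin{proof}
Fix $L\in(0,1]$ and $\ell=Le_1$, and let $u=\lim u_k\in\mathcal U$. Apply Lemma~\ref{restrict} with $\kappa=\ep_0L$, and then \eqref{flat}. We obtain constants $\ep_L,\vartheta_L,c_L>0$, independent of $u$, with the following property:
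\begin{equation}\label{reg}
\begin{gathered}
\text{if }\osc_{B_r(x_0)}(u-\ell\cdot x)\le\ep_Lr,\text{ then for large $k$}\\
|Du_k-\ell|\le\ep_*L\quad\text{and}\quad[Du_k]_{C^{0,\alpha_1}}\le c_Lr^{-\alpha_1}\quad\text{in }B_{\vartheta_Lr}(x_0).
\end{gathered}
\end{equation}
The same bounds then hold for $u$. In Steps 1--3 we assume $|Du|\le L$ in $\R^n$, and let $\Sigma$ be the set of points where $u$ is differentiable with $Du=\ell$. We show that $\Sigma$ is either empty or $\R^n$.

\smallskip
\textit{Step 1. Estimates at a boundary point of $\Sigma$.} By \eqref{reg}, $u$ is $C^{1,\alpha_1}$ near each point of $\Sigma$, and there $\Sigma$ is the zero set of $\psi_0=L-\partial_1u\ge0$. Suppose that $\Sigma$ is not open. After a translation, we find $r_0>0$ and an open ball $B\subset B_{r_0/2}$ such that $u(0)=0$, the bounds in \eqref{reg} hold in $B_{3r_0}$, and
\[
\psi_0>0\ \text{ in }B,\qquad0\in\partial B\cap\Sigma.
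\]
Choose $\bar y\in B$ with $u(\bar y)\ne0$. Then $w(0,t\bar y)\to0$ as $t\to0$, while $w(0,\bar y)\ne0$. Hence there are a closed cylinder $K\subset B$ with axis parallel to $\bar y$, a radius $r<r_0/2$ with $B_r\cap K=\emptyset$, and an interval $[a,b]$, with the following properties. For large $k$ and $x\in B_r$, the quotient $w(x,\cdot)$ of $u_k$ takes all values in $[a,b]$ on each maximal segment of $K$ parallel to the axis. Moreover, by \eqref{g1}, $g_k(b-\ep)-g_k(a)\ge C^{-1}$ for all small $\ep$. In Steps 1 and 2, $C$ may depend on $u$, but not on $k$ or on the parameter $\delta$ below.

Let $\delta>0$ be small, $d=\delta^{2/\alpha_1}$ and $\xi=de_1$, and let $k$ be large depending on $\delta$. In the rest of Steps 1 and 2, $U,w,F$ and $\Phi$ refer to $u_k$ and $g_k$. Put
\[
\psi(x)=L-\frac{u_k(x+\xi)-u_k(x)}d,\qquad Z(x,y)=\frac{g_k(w(x,y))-g_k(w(x+\xi,y+\xi))}d.
\]
Since
\begin{equation}\label{diff}
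w(x,y)-w(x+\xi,y+\xi)=d\,\frac{\psi(y)-\psi(x)}{|x-y|^s},
\end{equation}
$Z$ has the sign of $\psi(y)-\psi(x)$. From $u_k\to u$ and $\psi_0\le C|x|^{\alpha_1}$ we get
\[
\psi\ge-\delta/4\ \text{ in }B_{2r_0},\qquad\psi\ge C^{-1}\ \text{ in }K,\qquad\psi\le\delta/8\ \text{ in }B_d.
\]
We claim that for all $x\in B_r$ with $\psi(x)\le\delta$,
\begin{equation}\label{claims}
\int_KZ(x,y)\,dy\ge C^{-1},\qquad F_{r_0}(x+\xi)-F_{r_0}(x)\le C\delta d.
\end{equation}
On $K$ we have $Z\ge d^{-1}(g_k(w)-g_k(w-d/C))$, and $w(x,\cdot)$ is $C$-Lipschitz. So the integral of $Z$ over each of the segments above is at least
\[
\frac1{Cd}\int_a^b\big(g_k(t)-g_k(t-d/C)\big)\,dt\ge C^{-1}.
\]
This proves the first inequality.

For the second, use Lemma~\ref{far} to choose $R=R(\delta)$ such that $|F_R(x+\xi)-F_R(x)|\le\delta d$ for all large $k$. Let $\tau=2\delta d/(\ep_*L)<d$. Since $u$ is $L$-Lipschitz and $u_k\to u$, for $r_0\le|h|\le R$ and large $k$ we have
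\[
U_x(h+\tau e_1)-U_{x+\xi}(h)\ge(L-\delta)d-L(d-\tau)-\delta d=(1-\ep_*)L\tau,
\]
and both terms on the left are bounded in modulus by $(1+\ep_*)L|h|$. Lemma~\ref{shift} gives $w_{x+\xi}(h)\le w_x(h+\tau e_1)$. Translating the variable of integration, we obtain
\[
\int_{B_R\setminus B_{r_0}}\big(g_k(w_{x+\xi})-g_k(w_x)\big)\,dm\le C\tau\sum_{\rho\ge r_0}\frac{\Phi_1(\rho)}\rho\le C\delta d.
\]
This proves \eqref{claims}.

\smallskip
\textit{Step 2. The set $\Sigma$ is open.} In the situation of Step 1, define for $\delta/4\le t\le\delta/2$
\[
\varphi=\varphi_t=\big(t-\psi-\delta|x|^2/r^2\big)_+\mathbf 1_{B_{2r_0}}.
\]
This function is Lipschitz and supported in $B_r$, and $\psi\le\delta$ where $\varphi>0$. Subtracting \eqref{weak} for $\varphi$ and for $\varphi(\cdot-\xi)$, and using symmetry and \eqref{claims}, we get
\begin{equation}\label{energy}
\iint_{\substack{|x-y|<r_0\\\varphi(x)>\varphi(y)}}Z(x,y)\frac{\varphi(x)-\varphi(y)}{|x-y|^{n+s}}\,dy\,dx=\int\frac{F_{r_0}(x+\xi)-F_{r_0}(x)}d\,\varphi\,dx\le C\delta\int\varphi\,dx.
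\end{equation}
The pairs with $y\in K$ contribute at least $C^{-1}\int\varphi\,dx$ to the left side. If the integrand is negative, then $\psi(y)<\psi(x)$ and
\[
\big(\varphi(x)-\varphi(y)\big)+\big(\psi(x)-\psi(y)\big)\le\delta\big(|y|^2-|x|^2\big)/r^2\le C\delta|x-y|.
\]
For such $y=x+h$ we thus have $|U_x(h)-U_{x+\xi}(h)|\le C\delta d|h|$. Apply Lemma~\ref{cross} with $V=U_x$, taking $W=U_{x+\xi}$ at these $h$ and $W=U_x$ elsewhere. For each $x$ with $\varphi(x)>0$, the negative part of the integrand then has integral at most $C\delta^2\sum_{\rho\le r_0}\rho\Phi_L(\rho)\le C\delta^2$.

For small $\delta$, \eqref{energy} therefore shows that $I(t)=\int\varphi_t\,dx$ satisfies
\[
I(t)\le C\delta^2|\{\varphi_t>0\}|=C\delta^2I'(t)\quad\text{for a.e. }t.
\]
Hence $I(\delta/4)\le e^{-1/(C\delta)}I(\delta/2)\le Ce^{-1/(C\delta)}$. But $\varphi_{\delta/4}\ge\delta/16$ in $B_d$, so $I(\delta/4)\ge C^{-1}\delta^{1+2n/\alpha_1}$. This is a contradiction for small $\delta$.

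\smallskip
\textit{Step 3. If $\Sigma$ contains a ball, then $\Sigma=\R^n$.} By scaling, it suffices to find $\sigma>0$, independent of $u$, such that $u=Lx_1$ in $B_1$ implies $u=Lx_1$ in $B_{1+\sigma}$. Here $w$ refers to $u$. Let $0<d\le\sigma<1/4$, $\xi=de_1$ and $\psi=L-\delta_\xi u/d\ge0$.

For $x\in B_1$ and $y\ne x$ we have $\partial_{x_1}w(x,y)\le-(1-s)L|x-y|^{-s}$. So $w(x,y)$ is a continuity point of $g_\infty$ for a.e. $(x,y)\in B_1\times\R^n$. Let $0\le\varphi\in C_c^\infty(B_{1-\sigma})$. We may then pass to the limit, by dominated convergence, in the difference of \eqref{weak} for $\varphi$ and for $\varphi(\cdot-\xi)$. Since $\psi=0$ in $B_{1-\sigma}$, \eqref{diff} gives
\[
\iint_{|x-y|<R}\varphi(x)\left[g_\infty(w(x,y))-g_\infty\Big(w(x,y)-\frac{d\,\psi(y)}{|x-y|^s}\Big)\right]\frac{dy\,dx}{|x-y|^{n+s}}=O(R^{-\eta}).
\]
The bracket is nonnegative, so it vanishes a.e. in $B_{1-\sigma}\times\R^n$.

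Suppose that $\psi\not\equiv0$ in $B_{1+\sigma}$. Then there is $y\in B_{1+\sigma}$ with $\psi(y)>0$ such that the bracket vanishes for a.e. $x\in B_{1-\sigma}$. As $w(\cdot,y)$ is continuous and strictly monotone in $x_1$, the function $g_\infty$ is locally constant, hence constant, on the interval $\{w(x,y):x\in B_{1-\sigma}\}$. This interval contains a number of modulus at most $L(3\sigma)^{1-s}$. Taking $x=\pm e_1/2$, it also contains one of modulus at least $L/6$. For small $\sigma$ this contradicts \eqref{g1}. Thus $\psi=0$ in $B_{1+\sigma}$ for all $d\le\sigma$. Since $|Du|\le L$, we get $Du=\ell$ there.

\smallskip
\textit{Step 4. Conclusion.} Let $u\in\mathcal U$ be nonconstant and $L=\|Du\|_{L^\infty(\R^n)}$. After a rotation, there are points of differentiability $z_j$ with $Du(z_j)\to\ell=Le_1$. For large $j$,
\[
r_j:=\sup\Big\{r:\ \osc_{B_\rho(z_j)}(u-\ell\cdot x)<\ep_L\rho\ \text{ for all }\rho\le r\Big\}>0.
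\]
If some $r_j$ is infinite, then \eqref{reg} with $r\to\infty$ shows that $u$ is affine. Otherwise, a subsequence of $(u(z_j+r_j\,\cdot)-u(z_j))/r_j$ converges to an $L$-Lipschitz function $\tilde u\in\mathcal U$ with $\osc_{B_1}(\tilde u-\ell\cdot x)=\ep_L$. By \eqref{reg} the convergence is in $C^1$ near the origin, so $D\tilde u(0)=\ell$. Steps 2 and 3 give $\tilde u=\ell\cdot x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider any blow-up sequence, and pass to a subsequence along which $(\ell_k,\lambda_k)$ converges. If $\lambda_k\to0$, then $v$ is affine by Lemma~\ref{linear}. Otherwise we use that $u_k$ is $(0,1)$-controlled in $B_{R_k}$. Its limit is affine by Proposition~\ref{liou}, and hence so is $v$. By \eqref{principle}, statement (I) holds for some universal $\sigma$. Now \eqref{c1a} and Lemma~\ref{start} give $\|u\|_{C^{1,\alpha}(B_{1/8})}\le c$ under \eqref{norm}, as required.
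\end{proof}

\section{Counterexamples}\label{sec5}

In this section we prove Theorem~\ref{sharp}. Put $\kappa=q(1-s)-1$, so that $\gamma\le\kappa<q-1$. Constants may now depend on the example.

\begin{proof}[Proof of Theorem~\ref{sharp}]
\textit{Step 1. The nonlinearity.} Let $\chi:\R\to[0,\infty)$ be continuous, smooth on $(0,\infty)$ and zero outside $(0,1)$. For small $\tau>0$ we prescribe it, together with an exponent $\sigma$, as follows:
\begin{align*}
&\text{for part (1):}&&\chi(\tau)=\tau^\gamma/\log(1/\tau),&&\sigma=\min\{1,q-1\};\\
&\text{for part (2):}&&\chi(\tau)=\tau^\sigma,&&\sigma\in[\gamma,1]\cap(0,\kappa).
\end{align*}
Let $g_0$ be smooth on $(0,\infty)$ with $g_0(t)=t^{q-1}$ on $[0,1/2]$, such that $tg_0'/g_0$ is nonincreasing and equals $\frac{p+q}2-1$ for $t\ge3/4$. Set
\[
g(t)=g_0(t)+\ep\chi(t-1)\qquad(t\ge0),
\]
and extend $g_0$ and $g$ as odd functions. For $t\ge1$, the quotient of $tg_0$ by the primitive of $g_0$ stays in a compact subset of $(p,q)$. Also, $\chi$ is bounded and $\chi'$ is bounded below. Hence, for small $\ep>0$, $g$ satisfies \eqref{growth} and \eqref{hol}, and $g(t)/t^{p-1}$ is nondecreasing. If $\gamma=1$, then $\chi'$ is bounded and \eqref{lieb} holds for $t\ne1$. In part (1) with $\gamma=1$ we have $\chi\in C^1$, and \eqref{lieb} holds everywhere.

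\smallskip
\textit{Step 2. The solution.} For small $a>0$, let $E_i^\pm=B_a(\pm3e_i)$, $i=1,2$, and let $E$ be the union of these four balls. Define
\[
f(z)=|z|^s\ \text{ on }E_1^\pm,\qquad f(z)=-|z|^s\ \text{ on }E_2^\pm,\qquad f=0\ \text{ elsewhere}.
\]
Let $u$ be the weak solution in $B_1$ with $u=f$ outside $B_1$. By uniqueness, $u$ is even, and it changes sign when $x_1$ and $x_2$ are exchanged. In particular $u(0)=0$, and $Du(0)=0$ if this derivative exists.

Fix $\delta\in(0,1)$ and test the equation with $\varphi=(u-\delta)_+\mathbf 1_{B_1}$. This gives
\[
\int_{B_1}\varphi(x)\int_{\R^n\setminus B_1}\frac{g(w(x,z))}{|z-x|^{n+s}}\,dz\,dx\ge0.
\]
Where $\varphi>0$, the inner integral is at most $ca^n-c^{-1}g(\delta)$, with $c$ independent of $a$. So $|u|\le\delta$ in $B_1$ if $a$ is small. By Theorem~\ref{lip}, $u$ is Lipschitz in $B_{1/4}$, uniformly in $a$ and $\delta$. Taking $\delta$ and then $a$ small, we obtain $|u(z)|\le|z|^s/8$ for all $z\notin E$. Consequently, for small $r$,
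\begin{equation}\label{pure}
|w(x,z)|\le1/2\quad\text{if }|x|\le3r,\ |z|\ge6r,\ z\notin E.
\end{equation}

\smallskip
\textit{Step 3. Expansion of the equation.} Suppose that the conclusion of the theorem fails. Then
\[
u(x)=o(|x|)\quad\text{and}\quad|Du(x)|\le c|x|^\alpha\quad\text{near the origin},
\]
with some $\alpha\in(0,1)$ in part (1), and with $\alpha=0$ in part (2). For small $r$, test the equation with a nonnegative bump function supported in $B_{ar}(2re_1+re_2)$, of integral $r^n$ and with gradient bounded by $c/r$. The integral over $B_{6r}\times B_{6r}$ is $O(r^{n+\kappa+\alpha(q-1)})$. Hence there is $x\in B_{ar}(2re_1+re_2)$ with
\begin{equation}\label{e0}
\int_{|z|>6r}\frac{g(w(x,z))}{|z-x|^{n+s}}\,dz\le c\,r^{\kappa+\alpha\sigma}.
\end{equation}
Write $\langle t\rangle=|t|^{q-2}t$. By \eqref{pure}, the left side equals $I_1+I_2+\ep I_3$, where
\begin{gather*}
I_1=\int_{\{|z|>6r\}\setminus E}\frac{\langle u(z)-u(x)\rangle}{|z-x|^{n+sq}}\,dz,\qquad I_2=\int_E\frac{g_0(w(x,z))}{|z-x|^{n+s}}\,dz,\\
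I_3=\int_E\operatorname{sign}(f(z))\,\frac{\chi(|w(x,z)|-1)}{|z-x|^{n+s}}\,dz.
\end{gather*}

In $I_1$ we first replace $u(x)$ by $0$, using $|\langle t-t'\rangle-\langle t\rangle|\le c|t'|^\sigma(|t|+|t'|)^{q-1-\sigma}$. We then expand $|z-x|^{-n-sq}$ to first order in $x$. The terms of order zero and one vanish by the two symmetries of $u$. This gives
\begin{equation}\label{e1}
|I_1|\le c|u(x)|^\sigma\int_r^1\rho^{\kappa-\sigma-1}\,d\rho+c\,r^2\int_r^1\rho^{\kappa+\alpha\sigma-3}\,d\rho.
\end{equation}
The integral $I_2$ is a smooth function of $(x,u(x))$ near $(0,0)$, so the same symmetries give
\begin{equation}\label{e2}
|I_2|\le c\big(|u(x)|+r^2\big).
\end{equation}
From \eqref{e0}--\eqref{e2} we conclude that
\begin{equation}\label{e3}
I_3\le c\,r^{\gamma+\alpha\sigma}\log(1/r)\ \text{ in part (1)},\qquad I_3\le o(r^\sigma)\ \text{ in part (2)}.
\end{equation}

\smallskip
\textit{Step 4. The singular term.} Uniformly for $z\in E$,
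\[
|w(x,z)|-1=s\,\frac{x\cdot z}{|z|^2}+o(r).
\]
Since $a$ is small, this quantity is at least $3sr/5$ on $E_1^+$, at most $2sr/5$ on $E_2^+$, and negative on $E_1^-\cup E_2^-$. Therefore
\[
I_3\ge m(E_1^+)\big[(1-cr)\chi(3sr/5)-(1+cr)\chi(2sr/5)\big].
\]
The right side is at least $c^{-1}r^\gamma/\log^2(1/r)$ in part (1), and at least $c^{-1}r^\sigma$ in part (2). Both bounds contradict \eqref{e3} as $r\to0$.
\end{proof}

\end{document}
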